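\documentclass[british,a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.25cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\setlist[enumerate]{label=(\roman*),noitemsep}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dgr}{d_{\mathrm{gr}}}
\newcommand{\pgr}{p_{\mathrm{unif}}}
\newcommand{\dist}{\mathbf{1}_{\mathrm{dist}}}
\DeclareMathOperator{\osc}{osc}

\title{Scaling limits of random maps\\with prescribed degrees on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
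\maketitle

\begin{abstract}
We determine all the scaling limits of uniform bipartite maps with prescribed face degrees on an orientable surface of any fixed genus. The rescaled maps converge to an explicit random metric space as soon as their rescaled degrees converge. We also prove that uniform bipartite quadrangulations of any non-orientable closed surface converge, which constructs the non-orientable Brownian surfaces. The first result provides stable and L\'evy surfaces in every genus. On the sphere, it shows that the biconditioned maps of Kortchemski \& Marzouk converge without extraction of a subsequence. The proofs rest on estimates for the geodesics of maps with finitely many faces, which are uniform in the number and sizes of these faces.
\end{abstract}

\section{Introduction}

The aim of this paper is to describe the large scale geometry of a random map of which both the topology and the face degrees are prescribed. We first state the results, then apply them to Boltzmann maps, and finally outline the method.

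\subsection{Random maps on surfaces}

Fix a closed connected surface $\S$, with Euler characteristic $2-h$. A map on $\S$ is a cellular embedding of a finite multigraph, considered up to homeomorphism and rooted at an oriented corner. We equip its vertex set with the graph distance $\dgr$ and the uniform probability measure $\pgr$. For each $n$, fix integers $d_{n,1}\ge\dots\ge d_{n,k_n}\ge1$, completed by zeros, and let $M_n$ be a uniform bipartite map on $\S$ whose faces have degrees $2d_{n,1},\dots,2d_{n,k_n}$. We assume that
\begin{equation}\label{eq:H}
\sigma_n^2=\sum_i d_{n,i}(d_{n,i}-1)\to\infty\qquad\text{and}\qquad d_{n,i}/\sigma_n\to\theta_i\quad\text{for every }i\ge1,
\end{equation}
and we set $\theta_0^2=1-\sum_{i\ge1}\theta_i^2$. The first condition means that the number of vertices tends to infinity. The second one always holds along a subsequence.

On the sphere, Le~Gall~\cite{LG13} and Miermont~\cite{Mie13} proved that quadrangulations converge to the Brownian sphere. Marzouk~\cite{Mar22} extended this to the whole case $\theta_1=0$, and to one large face, which leads to the Brownian disks of~\cite{BM17}. For general $\theta$ he obtained tightness and the convergence of the distances to one point~\cite{Mar24}; see also Blanc-Renaudie~\cite{BR22}. With infinitely many large faces, uniqueness of the limit was established by Curien, Miermont \& Riera~\cite{CMR25} for the stable planar maps of~\cite{LGM11}. In higher genus, Bettinelli \& Miermont~\cite{BM22} treated quadrangulations with finitely many boundaries. Our first result requires no restriction on the degrees.

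\begin{thm}\label{thm:main}
Let $\S$ be orientable and assume~\eqref{eq:H}. Then
\[\big(V(M_n),(2\sigma_n)^{-1/2}\dgr,\pgr\big)\xrightarrow[n\to\infty]{(d)}\M(\S,\theta)\]
for the Gromov--Hausdorff--Prokhorov topology, where the compact space $\M(\S,\theta)$ is defined in Sec.~\ref{sec:limit}.
\end{thm}

On non-orientable surfaces, Chapuy \& Do{\l}\k{e}ga~\cite{CD17} coded quadrangulations by labelled one-face maps, and subsequential limits are known to exist~\cite{Bet22}. Their construction involves non-local choices of orientation, and the uniqueness of the limit was left open.

\begin{thm}\label{thm:nonor}
Let $\S$ be any closed connected surface, orientable or not, and let $Q_n$ be a uniform bipartite quadrangulation of $\S$ with $n$ faces. Then $(V(Q_n),(8n)^{-1/4}\dgr,\pgr)$ converges in distribution, for the same topology, to the space $\M(\S,\theta)$ with $\theta_0=1$.
\end{thm}

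On the sphere this space is the Brownian sphere with distances divided by $\sqrt3$. None of the uniqueness theorems quoted above is used in our proofs.

\subsection{Applications to biconditioned maps and L\'evy maps}

Given its face degrees, a Boltzmann map is uniform, however its size has been conditioned. Theorem~\ref{thm:main} and Skorokhod's representation therefore give the following.

\begin{cor}
Let $M_n$ be random bipartite maps on an orientable surface $\S$ which are uniform given their face degrees. Suppose that $r_n\to\infty$ and that $(\sigma_n/r_n,(d_{n,i}/\sigma_n)_{i\ge1})$ converges in distribution to $(\sigma,\theta)$, with $\sigma>0$. Then $(V(M_n),(2r_n)^{-1/2}\dgr,\pgr)$ converges in distribution to $\M(\S,\theta)$ with distances multiplied by $\sqrt\sigma$.
\end{cor}

Kortchemski \& Marzouk~\cite{KM23} considered stable Boltzmann planar maps conditioned on their numbers of edges and vertices. In the critical window they proved that the largest degrees and the sum of the squared degrees converge, and they deduced tightness. By the corollary these maps converge, so their skewed-stable maps are uniquely defined. The same goes for the L\'evy maps of~\cite{KM24}, with or without a Gaussian part, which answers the first open question of that paper.

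\subsection{Method}

The limit is obtained by gluing a tree of geodesics along a closed relation, and the difficulty is that gluing is not continuous. By Le~Gall's re-rooting argument~\cite{LG13}, it suffices to overcome this for one approximation of each pair $(\S,\theta)$. We choose maps with a fixed number $k$ of very large faces. They have only boundedly many ambiguous vertices, even on non-orientable surfaces, and their labels become Gaussian. All the work consists in being uniform in $k$ and in the degrees.

On the sphere we follow the general plan of~\cite{LG13,Mie13,CMR25}. A typical geodesic is made of pieces of geodesics towards the root, apart from a small set which is handled by volume estimates. As in~\cite{Mie13}, this set is studied through Miermont's construction with several sources~\cite{Mie09}. Neither scale invariance nor exact formulae are available here. We replace them by a Poisson description of spines, akin to that of Camarri \& Pitman~\cite{CP00}, the arcsine law, and Cameron--Martin shifts. We pass to other surfaces by cutting along geodesics, an idea we take from~\cite{BM17,BM22}.

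\subsection{Open questions}

We do not treat non-bipartite maps. On non-orientable surfaces, our main identity (Proposition~\ref{prop:key}) holds for every $\theta$, but we lack a tractable bijection beyond quadrangulations. We expect Theorem~\ref{thm:main} to hold there as well.

\subsection{Plan of the paper}

In Sec.~\ref{sec:mobiles} we define the limits and reduce both theorems to one identity in law. Sec.~\ref{sec:finite} introduces maps with finitely many faces. On the sphere, we bound the volume of their balls in Sec.~\ref{sec:volume} and study their geodesics in Sec.~\ref{sec:geo}. Sec.~\ref{sec:surfaces} deals with the other surfaces and completes the proofs. The convergence of the coding objects is deferred to Appendix~\ref{sec:app}.

\section{Labelled mobiles and their limits}\label{sec:mobiles}

\subsection{Codings}

Let $\T=\mathbb R/\mathbb Z$. A \emph{coding} is a pair $(Z,\Lambda)$, where $Z$ is a continuous function on $\T$, taken up to an additive constant, and $\Lambda\subset\{(s,t):Z_s=Z_t\}$ is closed, symmetric, and contains the diagonal. We use the uniform and Hausdorff topologies. The pseudo-distance
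\[D^\circ(s,t)=Z_s+Z_t-2\max\big(\min\nolimits_{[s,t]}Z,\min\nolimits_{[t,s]}Z\big)\]
defines a real tree. A \emph{route} with $N$ links from $s$ to $t$ is a sequence $(s_i,t_i)_{i\le N}$ with $s_1=s$, $t_N=t$, and $(t_i,s_{i+1})\in\Lambda$. Its cost is $\sum_iD^\circ(s_i,t_i)$. Let $D^N(s,t)$ be the least such cost and $D^*=\inf_ND^N$. Each $D^N$ is a continuous function of the coding, and $D^*$ is the largest pseudo-distance below $D^\circ$ which vanishes on $\Lambda$. The space of the coding is $\T/\{D^*=0\}$, equipped with $D^*$ and the image of the Lebesgue measure.

A \emph{mobile} on $\S$ is a one-face map whose vertices are properly coloured black and white, rooted at a white corner. The root orients the face, and we orient each black vertex as its first corner. A labelling assigns integers to the white vertices, up to a shift, with increments at least $-1$ around each black vertex. We picture a black vertex of degree $d$ as a \emph{loop} of length $d$ through its neighbours.

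Sample a uniform labelled mobile with black degrees $(d_{n,i})_i$. Place its white corners evenly on $\T$, let $Z^n$ interpolate their labels divided by $\sqrt{2\sigma_n}$, and let $\Lambda^n$ consist of the diagonal and the pairs of corners of a same vertex.

In the setting of either theorem, pointed maps are in two-to-one correspondence with labelled mobiles. See~\cite{BDG04,Cha09,BFG14} for orientable surfaces, and~\cite{CD17,Bet22} for quadrangulations, where black vertices have degree two and are erased. The white vertices are the unpointed vertices of the map, and their labels are the distances to the pointed one, up to a shift. Moreover, the rescaled graph distance $D_n$ between corners satisfies
\begin{equation}\label{eq:bound}
D_n\le D^\circ+2/\sqrt{2\sigma_n}.
\end{equation}

\subsection{The limit spaces}\label{sec:limit}

\paragraph{The sphere.} Let $B$ be a Brownian bridge and $(U_i)$ be independent uniform times. View
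\[X_t=\theta_0B_t+\sum_{i\ge1}\theta_i(\mathbf 1_{U_i\le t}-t)\]
as a function on $\T$. Let $\Lambda$ be the closed symmetric set spanned by the pairs $(s,t)$ such that $X_{t-}\in\{X_{s-},X_s\}$ and $X\ge X_{t-}$ on the arc $(s,t)$. Read from its minimum, $X$ codes a looptree with loops of lengths $\theta_i$. Let $Z$ be the conditionally Gaussian label process denoted by $Z^{\theta,1/3}$ in~\cite{Mar24}: each loop carries a Brownian bridge, and the continuous part carries a Brownian snake with variance $1/3$.

\paragraph{Other surfaces.} We adapt the decomposition of~\cite{CMS09}. A rooted \emph{kernel} is a one-face map on $\S$, rooted at a leaf, whose other vertices, the \emph{nodes}, have degree at least $3$. There are finitely many of them. From each one we build a measure on \emph{cores}.
\begin{itemize}[noitemsep]
\item A node of degree $q$ becomes the loop $i$, of length $\theta_i$, with weight $\theta_i^{q-1}/(q-1)!$. Its edges are attached in order at uniform points. A node of degree $3$ may instead remain a point, with weight $\theta_0^2/2$.
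\item An edge becomes a \emph{chain}, whose duration $T$ is sampled from the Lebesgue measure. During $[0,T]$, copies of the loop $i$, called \emph{beads}, arrive as a Poisson process of rate $\theta_i$. A bead is crossed between two uniform points, and gives one arc to each side of the chain. In addition, each side gains a length $\theta_0^2/2$ per unit of time.
\end{itemize}
Put a Brownian bridge on each loop, and along each chain a Brownian motion with variance $\theta_0^2/6$ per unit of time. These increments define labels if and only if their sums along $h$ basic cycles, the \emph{holonomies}, vanish. We condition on this event and let $\varrho$ be the density of the holonomies at $0$. Finally we weight the core by
\begin{equation}\label{eq:weight}
\varrho\,\Theta_C\exp(-\theta_0^2T_{\rm tot}^2/2)\,\dist.
\end{equation}
Here $\Theta_C$ is the length of its contour, $T_{\rm tot}$ is the sum of the durations, and $\dist$ requires that no index $i\ge1$ be used twice. The total weight is positive, and finite by Appendix~\ref{sec:app}. We normalise it to $1$.

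Given the core, perform the spherical construction (extended by scaling) with $\theta_0$, the unused loops, and an extra loop of length $\Theta_C$. Wrap the extra loop around the contour of the core, starting from a uniform point. Replace its labels by those of the core, and shift each looptree attached to it accordingly. Add to $\Lambda$ the pairs of points of this loop that land on the two sides of a chain at the same instant, or on the same attachment point of a bead.

In both cases, $\M(\S,\theta)$ is the space of the resulting coding.

\subsection{Reduction to an identity in law}

\begin{prop}\label{prop:coding}
Under~\eqref{eq:H}, the codings $(Z^n,\Lambda^n)$ are tight, and for every subsequential limit the pair $(Z,D^*)$ has the law described in Sec.~\ref{sec:limit}. Moreover, one can select a corner at each white vertex so that the empirical measure of the selected times converges in probability to the Lebesgue measure.
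\end{prop}

\begin{prop}\label{prop:key}
For every $\S$ and $\theta$, if $\xi$ and $\xi'$ are independent uniform times, then the coding of Sec.~\ref{sec:limit} satisfies
\begin{equation}\label{eq:star}
D^*(\xi,\xi')\overset{(d)}{=}Z_\xi-\min Z.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:nonor}]
By~\eqref{eq:bound}, the triples $(Z^n,\Lambda^n,D_n)$ are tight. In a subsequential limit, $D$ is a continuous pseudo-distance below $D^\circ$ which vanishes on $\Lambda$, so $D\le D^*$. The pointed vertex is uniform, so the distance between two uniform vertices has the law of the distance from one of them to the pointed vertex. Hence $D(\xi,\xi')$ has the law of $Z_\xi-\min Z$. By~\eqref{eq:star}, $D=D^*$ almost everywhere, and thus everywhere. The uniform convergence of $D_n$ and the last claim of Proposition~\ref{prop:coding} imply the Gromov--Hausdorff--Prokhorov convergence.
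\end{proof}

\section{Maps with finitely many faces}\label{sec:finite}

From now on $\theta$ is \emph{finite}, meaning that $\theta_0=0$ and only $\theta_1,\dots,\theta_k$ are nonzero. Except in the proof of Lemma~\ref{lem:enc}, constants never depend on $\theta$. Set
\[\Theta=\sum_i\theta_i,\qquad A(y)=\sum_i\frac{\theta_i^2}{y+\theta_i},\qquad g(y)=\frac{y}{A(y)}.\]
The function $A$ decreases and is at most $\Theta$, whereas $yA(y)$ increases and is at most $1$. Hence $Kg(y)\le g(Ky)\le K^2g(y)$ for $K\ge1$. Also $y^2\le g(y)\le2y$ for $y\le1$.

Our estimates involve a small parameter $r$. An event is \emph{negligible} if its measure is $O(r^p)$ for every $p$, uniformly in $\theta$. We write $a\lesssim b$ if, for every $\varepsilon>0$, we have $a\le r^{-\varepsilon}b$ for small $r$, outside a negligible event. For discrete maps, the limit $n\to\infty$ is always taken first.

\subsection{Gluings of loops}

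Take $k$ oriented loops of lengths $\theta_i$. A \emph{gluing} of excess $j$ is a set of $k-1+j$ disjoint pairs of points, called \emph{pinches}, whose identification gives a connected space. Each pinch is either straight or twisted. A \emph{contour} follows the loops and switches strand at each pinch, reversing its direction if the pinch is twisted. Capping the loops and the $s$ contours with disks gives a surface with $h=j+1-s$. The disks that cap the contours are the \emph{cells}, which we number. A gluing of excess $0$ is a looptree.

Let $\nu$ be the Lebesgue measure on the positions of the pinches, with independent fair twists, divided by $\Theta^{k-2+j}\prod_i\theta_i$. Put independent Brownian bridges on the loops, let $\varrho$ be the density at $0$ of their $j$ holonomies, and condition these to vanish. The measure $\varrho\,\nu$, together with these labels, is denoted by $\mu_s$ for the sphere with $s$ cells, and by $\mu^\S$ for $\S$ with one cell. By Cayley's formula, $\mu_1$ is a probability measure. Contours are run at speed $\Theta$, so a gluing with one cell and a uniform origin is a coding.

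Given the gluing, the labels form the Gaussian free field of a metric graph, and the variances of increments are effective resistances. Write $\|\varphi\|^2=\int(\varphi')^2$ for the energy of a function. By the Cameron--Martin formula and H\"older's inequality, for $p>1$,
\begin{equation}\label{eq:CM}
\text{if $Z\in\mathcal A$ implies $Z+\varphi\in\mathcal B$, then}\quad\P(Z\in\mathcal A)\le e^{p\|\varphi\|^2/2}\,\P(Z\in\mathcal B)^{1-1/p}.
\end{equation}

Now let $M$ be a uniform bipartite map on $\S$ with $k$ numbered faces of degrees $2\lfloor n\theta_i\rfloor$, each with a distinguished oriented corner. Put $\omega=\sqrt{2n}$. Give each vertex an independent uniform local orientation.

A \emph{height function} $\ell$, taken up to a shift, changes by $\pm1$ along each edge. Its local minima are its \emph{sources}, and a \emph{descent} is a path along which it decreases. The \emph{successor} of an edge is the first downward edge met when turning around its lower end. A vertex with $m\ge2$ downward edges is called a pinch. Split it into $m$ vertices, each keeping one downward edge and the edges of which it is the successor. This turns $M$ into a forest with one tree, or cell, per source. We say that $\ell$ is \emph{generic} if $m=2$ for every pinch and no descent joins two pinches. The faces of $M$ then form a gluing, whose contours are those of the trees. This is a variant of the constructions of~\cite{Mie09,BFG14}.

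\begin{lem}\label{lem:enc}
Let $P_n$ be the number of pointed planar maps with these faces, and let $j=s-1+h$. Give mass $P_n^{-1}(\omega|V(M)|)^{-j}$ to each pair $(M,\ell)$ with $s$ numbered sources. As $n\to\infty$, the mass of the non-generic pairs tends to $0$. The others, with lengths divided by $2n$ and labels by $\omega$, converge weakly to $\varrho\,\nu$ with its labels. When $s=1$, with high probability no descent from a uniform vertex meets a pinch.
\end{lem}

\begin{proof}
Each face carries a bridge with steps $\pm1$. Splitting a pinch cuts $m$ corners, each next to a downward edge, and thus marks $m$ steps. The bridges and the cyclically ordered groups of marked steps determine the heights along the contours. They therefore determine the forest, and then $(M,\ell)$. By Euler's formula $\sum(m-1)=k-1+j=:p$. A pinch with $m=2$ is straight when its two steps have the same sign.

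Conversely, take $p$ pairs of steps whose upper ends have matching labels and which form a gluing of the right topology. Folding each contour into a tree inverts the construction, provided that the marked corners fall on distinct vertices of the forest.

The simple random walk satisfies
\begin{equation}\label{eq:heat}
\P(S_m=x)\le Cm^{-1/2}e^{-c|x|/\sqrt m}.
\end{equation}
Fix the marked corners and sum over their labels. We find that uniform bridges match with probability at most $C\omega^{-j}\prod(m/n)^{-1/2}$, where $m$ runs over the lengths of the arcs between marked corners. This bound is integrable in the rescaled positions. Configurations with fewer than $2p$ marked corners therefore contribute a fraction $O(1/n)$.

For the other configurations we use dominated convergence, the local limit theorem, and the invariance principle for bridges. On average over parities, the matching probability is $(\varrho+o(1))\omega^{-j}$, and the signs of the marked steps become fair and independent. Each $(M,\ell)$ is counted $2^p$ times, so each unit of excess brings a factor $(2n)^2\Theta/(2\omega)\sim\omega|V(M)|$, which is the claimed normalisation.

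Finally, suppose that the vertex of a marked corner is an ancestor, in the broad sense, of that of another marked corner or of a uniform corner. In the limit, the labels then have a one-sided local minimum at a pinched point, which has measure zero.
\end{proof}

When $s=1$, the map $M$ is a tree with boundedly many identifications, so $\dgr/\omega$ converges to $D^*$. Since the source is a uniform vertex, we obtain:
\begin{equation}\label{eq:finite}
\text{the identity~\eqref{eq:star} holds under $\mu^\S$, normalised to be a probability measure.}
\end{equation}

\subsection{Cores and chains}

Mark $p\ge0$ independent uniform points of a gluing. Repeatedly delete the unmarked loops that carry a single pinched point. What remains is the core $C$, of length $\Theta_C$. Its special points are the marks and the points pinched within $C$. A loop with two special points is a bead, and one with $q\ge3$ is a node. Nodes and marks are the vertices of the kernel, whose edges are chains of beads, possibly empty. Let $\P_T$ be the law of the Poisson chain of duration $T$ from Sec.~\ref{sec:limit}.

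\begin{lem}\label{lem:core}
For a given kernel, the image of $\nu$ on cores is, up to a constant depending only on the kernel,
\[\Theta_C\,\dist\prod_{\rm nodes}\Big(\sum_i\theta_i^{q-1}\,\dd u\Big)\prod_{\rm chains}(\dd T\,\P_T),\]
where $\dd u$ is the uniform law of the relative lengths of the $q$ arcs. If the core is a single cycle of beads, the formula is $\dist\sum_i\theta_i^2\,\dd u\,\dd T\,\P_T$, where $i$ is a bead chosen proportionally to its length.
\end{lem}

\begin{proof}
By Cayley's formula for forests, the attachments of the other loops have total mass $\Theta_C\Theta^{k-|C|-1}\prod_{i\notin C}\theta_i$. A core loop with $q$ special points contributes $\theta_i^q$, and the marks contribute $\Theta^{-p}$. After normalisation, the exponent of $1/\Theta$ is $|C|+j+p-1$, which is the number of beads plus the number of chains. Finally, $\int\dd T\,\P_T$ gives mass $\Theta^{-m-1}\theta_{i_1}\cdots\theta_{i_m}$ to the sequence $(i_1,\dots,i_m)$. For a cycle, the factor $\Theta_C$ is spent on choosing $i$.
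\end{proof}

A bead with arcs $\theta_iu$ and $\theta_i(1-u)$ has resistance $\theta_iu(1-u)$. For a chain, let $S$ be the total length, $R$ the total resistance, and $S^-$ the sum of the shorter arcs.

\begin{lem}\label{lem:chain}
Under $\P_T$, for every $y>0$:
\begin{enumerate}
\item $\E[A(S)]\le1/T$;
\item $\E[(R+y)^{-a}\mid\text{lengths of the beads}]\le C_a(S+y)^{-a}$ for $0<a<1$;
\item $\P(S^-\le y)\le e^{1-cTA(y)}$ and $\P(S\ge y)\le2TA(y)$;
\item $\E[\dist\,e^{(T+S)/20}]\le Ce^{-T/10}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Mecke's formula, $T\,\E[A(S)]=\E[\sum_{\rm beads}\theta_i/S]\le1$. For (ii), the ratio $(R+y)/(S+y)$ is a weighted average of $1$ and of the variables $u(1-u)$, so Jensen's inequality applies. For (iii), use $\E[e^{-S^-/y}]\le e^{-cTA(y)}$ and $S/(y+S)\le\sum_{\rm beads}\theta_i/(y+\theta_i)$. Finally, $\E[\dist\,e^{S/20}]=\prod_i(1+T\theta_ie^{\theta_i/20})e^{-T\theta_i}$. Since $x-\log(1+x)\ge0.3\min(x,x^2)$, this is at most $e^{-0.3T+0.1T}$ when $T\ge1$.
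\end{proof}

\subsection{Labels and forests}

For $I\subset\{1,\dots,k\}$, let $X^I_t=\sum_{i\in I}\theta_i(\mathbf 1_{U_i\le t}-t)$. The inequality $e^{-x}\le1/(1+x)$ gives $\E[e^{-X^I_t/y}]\le e^{t/g(y)}$. As $X^I_t/(1-t)$ is a martingale, Doob's inequality yields, for $y\le1/4$,
\begin{equation}\label{eq:doob}
\P\big(\inf\nolimits_{t\le g(y)}X^I_t\le-Ky\big)\le e^{1-K/2}.
\end{equation}

\begin{lem}\label{lem:mod}
Under $\mu_1$, let $J\subset\T$ be an interval of length at most $g(y)$, with $y\le1/4$. Its diameter in the looptree and its label oscillation satisfy $\E[\operatorname{diam}(J)^p+(\osc_JZ)^{2p}]\le C_py^p$ for every $p\ge1$. In particular, $\osc_\T Z$ has uniformly bounded moments.
\end{lem}

\begin{proof}
Follow the contour and record the length which remains to be visited on the loops already entered. By the cycle lemma, this process is $X$ read from its minimum~\cite{AMP04}. If $[s,t]$ avoids the root, the distance between its ends is at most $X_s-\inf_{[s,t]}X$ plus the same quantity for the reversed contour. The looptree is invariant under reversal and re-rooting. By~\eqref{eq:doob}, this distance thus has exponential tails at scale $y$ when $t-s\le g(y)$. Given the looptree, $Z_t-Z_s$ is Gaussian with variance at most this distance. Since $2^{-i}g(y)\le g(2^{-i/2}y)$, dyadic chaining concludes.
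\end{proof}

Given a labelled core, the other loops form looptrees attached to it. For a portion of the core, its \emph{mass} is the contour time spent on it and on the looptrees attached to it. Its \emph{depth} is the largest label oscillation of one of these looptrees.

\begin{lem}\label{lem:forest}
Condition on the labelled core, and fix disjoint portions of lengths $\lambda_1,\dots,\lambda_m$ with sum $\lambda$.
\begin{enumerate}
\item For $y\le1/4$, their total mass is at most $g(y)$ with probability at most $2e^{1+\Theta_C-\lambda/(2y)}$.
\item Let $\zeta_i$ be i.i.d.\ with $\P(\zeta_i>z)=\min(1,C/z)$. The vector of their depths lies in an increasing set $\mathcal A$ with probability at most $2\,\P((\zeta_i\sqrt{\lambda_i})_i\in\mathcal A)+2\lambda/\Theta_C$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the free model, in which each loop outside $C$ is attached to an independent uniform point of the union of all the loops. The true law is the free one conditioned to create no cycle, an event of probability $\Theta_C/\Theta$. If the portions have total mass $x$, the law of what is attached to them thus has density $(\Theta_C-\lambda)/(\Theta_C(1-x))$ with respect to the free one. This is at most $2$ when $x\le1/2$. Under the true law $\E[x]=\lambda/\Theta_C$ by symmetry, so $\P(x>1/2)\le2\lambda/\Theta_C$. It remains to study the free model.

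Explore the portions and their descendants at speed $\Theta$. The length discovered but not yet explored evolves as $\lambda+X^I_t-\Theta_Ct$, where $I$ is the complement of $C$. Then (i) follows from~\eqref{eq:doob}.

For (ii), explore the portions one after the other at unit speed. The active length $W$ starts from $\lambda_i$. Each undiscovered loop is found at a rate equal to the inverse of the total unexplored length, so $W$ is a supermartingale. Let $K=z\lambda_i$. Then $W$ exceeds $K$ with probability at most $1/z$. Until then, each undiscovered loop $l$ lowers the drift of the supermartingale $1-e^{-W/K}$ by at least its rate times $c\min(\theta_l/K,1)^2$. Hence the sum of $\min(\theta_l/K,1)^2$ over the loops found until then has mean at most $C/z$. It follows that, given the previous portions, the loops found satisfy $\sum\theta_l^2\le K^2$ except with probability $C/z$.

Given their sets of loops, the attached looptrees are independent rescaled samples of $\mu_1$. By Lemma~\ref{lem:mod}, when $\sum\theta_l^2\le K^2$, the depth exceeds $z\sqrt{\lambda_i}$ with probability at most $CK^2/(z^4\lambda_i^2)=C/z^2$.
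\end{proof}

\section{Volume of balls}\label{sec:volume}

In this section and the next one, $\S$ is the sphere. Divide $\T$ into $\lceil1/g(r^2)\rceil\le2r^{-4}$ equal intervals, the \emph{$r$-blocks}.

\begin{prop}\label{prop:vol}
Under $\mu_1$, all $r$-blocks have label oscillation $\lesssim r$. In the map $M$ with one uniform source, every ball of radius $\lesssim r\omega$ meets $\lesssim1$ of the $r$-blocks.
\end{prop}

\begin{proof}
The first claim follows from Lemma~\ref{lem:mod}, which also shows that all blocks have diameter $\lesssim r^2$ in the looptree.

\emph{Balls of the looptree.} We use Lemma~\ref{lem:core} to bound the probability that $p$ marks lie within distance $y$ of another one. By Lemma~\ref{lem:chain}(iii), each chain contributes at most $C/A(y)$. A node of degree $q$ contributes at most $C\sum_i\min(\theta_i,y)^{q-1}\le Cy^{q-2}A(y)$. There are $p$ more chains than nodes, and $\sum(q-2)=p-1$. By Lemma~\ref{lem:chain}(iv), we may assume $\Theta_C\le1/y$ at a cost $Ce^{-c/y}$. The $p$-th moment of the mass of the ball is therefore at most $C_py^{-2}g(y)^p$. By a union bound, every looptree ball of radius $\lesssim r^2$ has mass $\lesssim g(r^2)$, and so meets $\lesssim1$ blocks.

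\emph{Bump functions.} Condition on the looptree. Let $y$ be the maximum of $r^2$ and of the diameters of the blocks. Let $K\lesssim1$ be the largest number of blocks met by a ball of radius $20y$. Pick a point $x_i$ in the block $i$, and a point $z$ at distance exactly $8y$ from $x_i$ in each block which contains one.

In a looptree, resistances are at least half of the distances. So the potential equal to $1$ at $x_i$ and to $0$ at $z$ has energy and Lipschitz constant at most $1/(4y)$. The minimum $\psi$ of these potentials is at least $3/4$ on the block $i$, and at most $1/4$ at distance $8y$ from $x_i$. Truncate $2\psi-1/2$ to $[0,1]$, and set it to $0$ beyond distance $8y$. We obtain a function $\varphi_i$ which equals $1$ on the block $i$ and has energy at most $K/r^2$.

\emph{Near-minima.} Colour the blocks with $K$ colours so that points $x_i$ of the same colour are more than $20y$ apart. Let $\eta=r/\sqrt K$, and call a block low if it meets $\{Z\le\min Z+\eta\}$. Suppose that a set $I$ of $p$ blocks of one colour consists of low blocks. After subtracting $2\eta\sum_{i\in I}\varphi_i$, which has energy at most $4p$, they become the $p$ blocks of this colour with the smallest minima. These last events are disjoint as $I$ varies. By~\eqref{eq:CM} and H\"older's inequality, the expected number of such sets $I$ is at most $C_pr^{-4}$. As $p$ is arbitrary, there are $\lesssim1$ low blocks. By the growth bounds on $g$, the set $\{Z\le\min Z+r\}$ has Lebesgue measure $\lesssim g(r^2)$.

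\emph{Balls of the map.} By Lemma~\ref{lem:enc}, the ball of radius $2r\omega$ around the source contains a proportion $\lesssim g(r^2)$ of the vertices. If some ball of radius $r\omega$ contains a proportion larger than $g(r^2)$, then given $M$ the source falls in it with probability at least $r^4$. The bound therefore holds for all centres at once, and extends to radii $\lesssim r\omega$. The blocks which meet such a ball are contained in a ball of radius $\lesssim r\omega$. Since $m$ steps of the contour visit at least $m/2-k$ vertices, the claim follows.
\end{proof}

\section{Geodesics on the sphere}\label{sec:geo}

This section is devoted to the following uniform approximation.

\begin{prop}\label{prop:sphere}
For every $\eta>0$ there exists $N$ such that $\mu_1(\sup(D^N-D^*)>\eta)\le\eta$ for every finite $\theta$.
\end{prop}

We prove two estimates on labels, and then translate them in terms of geodesics. Fix $\alpha\in(0,1/10)$. A pinch has \emph{type $ab$} if its two corners lie in the cells $a$ and $b$. When $a\ne b$ it belongs to the core, and all pinches of its chain have this type.

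\subsection{Two sources}

Under $\mu_2$ the core is a cycle of beads; let $x$ be its lowest pinch. Let $\mathcal F$ be the event that there is another pinch $z$ of the core with $Z(z)\le Z(x)+r$ such that, in one of the cells, both contour intervals between $x$ and $z$ reach the label $Z(x)-r^{1-\alpha}$.

\begin{lem}\label{lem:two}
We have $\mu_2(\mathcal F)\lesssim r^{\alpha/4}$.
\end{lem}

\begin{proof}
Here $\varrho=(2\pi R)^{-1/2}$, where $R$ is the sum of the resistances of all the beads. By Jensen's inequality, $\sum_i\theta_i^2(S+\theta_i)^{-a}\le A(S)^a$ for $a<1$. Lemmas~\ref{lem:core} and~\ref{lem:chain} and H\"older's inequality then give $\int(e^{c\Theta_C}+\Theta_C^{-1/4})\,\dd\mu_2\le C$. We may thus assume that $r\le\Theta_C\lesssim1$. Set $y_1=r^{2-\alpha/2}$ and $y_2=r^{2-\alpha}$.

Given the gluing, the labels of the pinches are values of the free field on a circle of length $R$, in which each bead occupies its resistance. Cut this circle into $\lesssim1/y_1$ arcs of length at most $y_1/2$. Let $\varphi_i$ equal $1$ on the arc $i$ and decrease linearly to $0$ at distance $y_1/2$. Let $\mathcal B_{i,m}$ be the event that $x$ lies in the arc $i$, and that the lowest pinch at distance at least $y_1/2$ from this arc has label in $Z(x)+[2mr,(2m+1)r]$.

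These events are disjoint. Subtracting $2mr\varphi_i$ sends $\mathcal B_{i,0}$ into $\mathcal B_{i,m}$, at an energy at most $16$ if $m\le r^{-\alpha/4}$. Summing~\eqref{eq:CM} over $i$ and these $m$, with $p$ large, gives $\sum_i\P(\mathcal B_{i,0})\lesssim r^{\alpha/4}$. Outside $\bigcup_i\mathcal B_{i,0}$, each pinch with label at most $Z(x)+r$ is joined to $x$ by a run of beads of resistance at most $y_1$.

Now condition instead on the sequence of beads and on the labels of the pinches, which determine $x$. The variables $u$ of the beads are independent, with densities proportional to $w^{-1/2}e^{-\delta^2/(2\theta_iw)}$, where $w=u(1-u)$ and $\delta$ is the label increment. The exponential increases with $w$, so $\P(w\le t)\le C\sqrt t$. In each direction from $x$, take the shortest run of beads of length at least $y_2$. If its resistance is at most $y_1$, then half of its length lies in beads with $w\le2y_1/y_2$. By Markov's inequality, this has probability at most $Cr^{\alpha/4}$.

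All candidates $z$ are now joined to $x$ within two runs of length less than $y_2$. By Kolmogorov's criterion along the contours of the core, the labels on these runs differ from $Z(x)$ by $\lesssim\sqrt{y_2}$. By Lemma~\ref{lem:forest}(ii), their depth exceeds $r^{1-\alpha}/2$ with probability at most $Cr^{\alpha/2}+4y_2/r$.
\end{proof}

\subsection{Three sources}

Under $\mu_3$, let $\mathcal E$ be the event that there is a pinch of type $12$ and that the lowest one, $x$, satisfies:
\begin{enumerate}[label=(E\arabic*)]
\item along the cell $2$, some pinch of type $23$ lies within time $2g(r^{2-4\alpha})$ of $x$;
\item for all pinches $z$ of type $23$ and $z'$ of type $13$, and each interval $J$ of the contour of the cell $3$ between them, $Z(z)+Z(z')-\min_JZ\ge Z(x)$.
\end{enumerate}

\begin{lem}\label{lem:three}
There is $\beta>0$, independent of $\alpha$, such that $\mu_3(\mathcal E)\lesssim y^{1/2+\beta}$, where $y=r^{2-5\alpha}$.
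\end{lem}

\begin{proof}
\textsc{Step 1: densities.} The kernel is a dumbbell, a figure eight, or a theta graph. Suppose that two holonomies contain respectively two disjoint arcs of a node $i$, of relative lengths $u$ and $u'$, and two independent chains of resistances $R$ and $R'$. The covariance matrix of these contributions has determinant at least $uu'(1-u-u')(R+\theta_i)(R'+\theta_i)$. This bounds the density of the holonomies given all the other bridges.

We integrate the arcs using Lemma~\ref{lem:chain}(ii), and sum over $i$ with weight $\theta_i^2$. By the Cauchy--Schwarz inequality, the result is at most $C\sqrt{A(S)A(S')}$. We apply this to the figure eight, and to the theta graph using only one half of each of two chains. For the dumbbell, the holonomies are independent, with variances at least $u(1-u)(R+\theta_i)$, and each node gives $C\sqrt{A(S)}$.

By Lemma~\ref{lem:chain}(i), $\sqrt{A(S)A(S')}$ has $L^2$ norm at most $C(TT')^{-1/2}$. With Lemma~\ref{lem:chain}(iv), we get $\int e^{c(T_{\rm tot}+\Theta_C)}\dd\mu_3\le C$. We may therefore assume that $T_{\rm tot}+\Theta_C\lesssim1$, after which we can drop the factor $\dist$.

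Apply Lemma~\ref{lem:forest}(i) to the stretches of length $y$ of the core which follow and precede $x$ along the cell $2$. Up to a negligible event, the interval in (E1) contains a length at most $y$ of the core. This interval includes an arc of a node. Such an arc has length at most $y$ with probability at most $C\min(1,y/\theta_i)$, and
\begin{equation}\label{eq:node}
\sum_i\theta_i^2\min(1,y/\theta_i)\le2yA(y).
\end{equation}

\textsc{Step 2: dumbbell and figure eight.} As the types $12$ and $23$ both occur, $2$ is the outer cell. The short arcs are thus not the inner arcs $u,u'$ of Step~1, and integrating them first gives a factor $C\min(1,y/\theta_i)$. For the figure eight, the weight $\theta_i^3$ becomes $y\theta_i^2$, and the total is $\lesssim y$. For the dumbbell, both nodes have a short arc and the middle chain has $S^-\le y$. By the Cauchy--Schwarz inequality and~\eqref{eq:node}, each node gives $C\sqrt{yA(y)A(S)}$. The middle chain gives $C/A(y)$, so the total is again $\lesssim y$.

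\textsc{Step 3: the theta graph.} Let $a$ be the node with a short arc, and run the three chains from $a$. We bound the density using the other node and the second halves of the chains $23$ and $13$. This leaves the measure $(T_{23}T_{13})^{-1/2}\dd T_{12}\dd T_{23}\dd T_{13}$, and all the remaining bridges are now \emph{unconditioned}.

Let $\tau=r^{-\varepsilon}/A(y)\ge1/\Theta$. By Lemma~\ref{lem:chain}(iii), up to a negligible event, $x$ occurs before time $\tau$ on the chain $12$. The labels of the pinches of this chain form a random walk with symmetric continuous steps. By Sparre Andersen's arcsine law~\cite[Sec.~XII.8]{Fel71}, such a walk with $m'$ steps has its minimum within the first $m$ steps with probability at most $C\sqrt{(m+1)/(m'+1)}$. Averaging over the Poisson clock gives $C\sqrt{\tau/T_{12}}$. With~\eqref{eq:node}, the theta graph contributes
\begin{equation}\label{eq:first}
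\lesssim yA(y)\cdot A(y)^{-1/2}\le y^{1/2}.
\end{equation}

This suffices if $A(y)\le y^{-9/10}$, so we assume the opposite. We may then also assume that
\[\theta_a\le y^{3/4},\qquad\min(T_{23},T_{13})\ge2y^{3/20},\qquad\Theta_C\ge y^{1/20}.\]
Indeed, larger nodes contribute at most $y^{1/4}$ to~\eqref{eq:node}, for a total $\lesssim y^{7/10}$. The other two cases gain a power of $y$ over~\eqref{eq:first}, from the integral over the durations and from the weight $\Theta_C$ respectively.

Give the label $0$ to the first pinch of the chain $12$. By Kolmogorov's criterion, $Z(x)\ge-y^{1/3}$ up to a negligible event. It remains to show that (E2), with right-hand side $-y^{1/3}$, has probability at most $Cy^c$, whatever the chain $12$ and the arcs of $a$.

\textsc{Step 4: shortcuts.} Call a dyadic number $t\in[y^{1/2},y^{1/4}]$ regular if $A(2t)\le0.9A(t)$. On this range $tA(t)$ lies in $[y^{1/10},1]$, and it is multiplied by at least $1.8$ at each irregular scale. So at least $c\log(1/y)$ scales are regular. Given a large constant $B$, we can select regular scales $t_1<\dots<t_m$, with $m\ge c_B\log(1/y)$, such that the times $\tau_i=1/A(t_i)\le y^{3/20}$ satisfy $t_{i+1}/t_i\ge\tau_{i+1}/\tau_i\ge B$.

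Put $\tau_0=0$. \emph{Stage $i$} consists of the beads of the chains $23$ and $13$ which arrive during $(\tau_{i-1},\tau_i]$, and stage $0$ is the node $a$. Let $\lambda_i$ be the length of stage $i$. By Lemma~\ref{lem:chain}(iii), $\sum_i\lambda_i\le y^{1/10}$ except with probability $Cy^{1/20}$. The event that we bound below is increasing in the depths of the stages. By Lemma~\ref{lem:forest}(ii), we may replace these depths by $\zeta_i\sqrt{\lambda_i}$, at the cost of a factor $2$ and an error $Cy^{1/20}$. The stages are then independent.

Let $O_i$ be the sum of the depth of stage $i$ and of the label oscillations on its pieces. Then $\P(O_i\ge z\sqrt{\lambda_i})\le C/z$. Moreover $\P(\lambda_i\ge B^{-l/2}t_{i+l})\le4B^{-l/2}$ for $l\ge1$, by Lemma~\ref{lem:chain}(iii). Therefore
\[\P\big(O_i\ge2^{-l}\sqrt{t_{i+l}}\big)\le C2^lB^{-l/4}.\]
Let $G_i$ be the largest $l$ for which this event occurs, or $0$ if there is none. Fix $B$ so that $\E[e^{G_i}]\le e^{1/8}$. Call $i\ge1$ \emph{clear} if $O_0+\dots+O_{i-1}\le\sqrt{t_i}$. At most $\sum_iG_i$ indices are not clear, so at least $m/2$ are clear, except with probability $Ce^{-m/4}$.

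Let $\Gamma\ge8$ be a large constant. Say that stage $i$ \emph{succeeds} if, on both chains, the label drops by at least $\Gamma\sqrt{t_i}$ across the stage, while no label on the stage or on its looptrees lies more than $\frac32\Gamma\sqrt{t_i}$ below the initial one. We claim that this has probability at least some $c>0$.

Since $t=t_i$ is regular, the loops with $\theta_l\le20t$ account for at least a tenth of $A(t)$. Hence $\tau_i\sum_{\theta_l\le20t}\theta_l^2\in[t/10,21t]$. On each chain, the total length and resistance of these beads thus have means of order $t$ and variances $O(t^2)$. The number of larger beads is an independent Poisson variable with mean at most $2$. By the Paley--Zygmund and Markov inequalities, with probability bounded below, both pieces have length at most $Ct$ and resistance at least $ct$. In this case, for $\Gamma$ large, the oscillations and the depth are at most $\Gamma\sqrt t/8$ with probability at least $1/2$. Add on each piece a harmonic drift of total $-\frac54\Gamma\sqrt t$. Its energy is bounded, so~\eqref{eq:CM} proves the claim.

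Being clear depends only on the earlier stages. Some clear stage therefore succeeds, except with probability $Ce^{-cm}\le Cy^{c'}$. Let $z$ and $z'$ be its last pinches, and let $J$ be the interval between them which passes through $a$. Then
\[Z(z)+Z(z')-\min\nolimits_JZ\le\big(2(1-\Gamma)+1+\tfrac32\Gamma\big)\sqrt{t_i}\le-y^{1/4}<-y^{1/3},\]
and (E2) fails.
\end{proof}

\subsection{Approximation of a typical geodesic}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
Choose $\alpha$ such that $(2-5\alpha)(1/2+\beta)>1$. Let $v_1,v_2,v_3$ be independent uniform vertices of $M$. By Lemma~\ref{lem:enc}, with high probability the geodesic $\gamma$ from $v_1$ to $v_2$ is unique, and it is a branch of the one-source trees of $v_1$ and of $v_2$. Its length is $|\gamma|\lesssim\omega$. Put $L=r^{1-\alpha}\omega$; we omit integer parts.

Call $t$ \emph{good} if a geodesic from $\gamma(t)$ to $v_3$ passes through $\gamma(t+L)$ or $\gamma(t-L)$. We first show that, outside a negligible event, the expected number of other values of $t$ is $O(r^c\omega)$.

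\emph{Confluent levels.} The height function
\[\ell_t=\min\big(\dgr(v_1,\cdot)-t,\ \dgr(v_2,\cdot)-|\gamma|+t\big)\]
has sources $v_1$ and $v_2$. A \emph{tie} is a vertex where the two terms agree. Ties have nonnegative labels, so $\gamma(t)$ is a lowest pinch of type $12$. Call $t$ \emph{confluent} if, from every tie with label at most $r\omega$, all geodesics to $v_1$ pass through $\gamma(t-L)$ and all geodesics to $v_2$ pass through $\gamma(t+L)$.

If $\ell_t$ is generic, a tie has exactly two maximal descents, and they part at a pinch of type $12$. So $t\in(L,|\gamma|-L)$ is then confluent unless $\mathcal F$ occurs. By Lemmas~\ref{lem:enc} and~\ref{lem:two}, the expected number of non-confluent levels is $\lesssim r^{\alpha/4}\omega$.

\emph{Light levels.} In the one-source tree of $v_2$, the subtree above $\gamma(t)$ is a contour interval $J_t$. It increases with $t$, and its ends are corners of $\gamma(t)$. By Proposition~\ref{prop:vol}, $\gamma$ meets $\lesssim r^{2\alpha-1}$ of the $r^{1-2\alpha}$-blocks, which bounds the number of times these ends change block. So for all but $\lesssim r^\alpha\omega$ values of $t$, the set $J_{t+6L}\setminus J_{t-1}$ has duration at most $2g(r^{2-4\alpha})$. Call $t$ \emph{light} if this holds, as well as the symmetric property for $v_1$.

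\emph{The dichotomy.} Fix a light $t\in(7L,|\gamma|-7L)$ such that $t\pm2L$ and $t\pm5L$ are confluent, and put $x=\gamma(t)$. Discarding $O(L)$ more levels, we assume that $\dgr(x,v_3)>4L$. Let $f_i=\dgr(v_i,\cdot)-\dgr(v_i,x)$, and let $\pi$ be a geodesic from $x$ to $v_3$. The function $e(m)=\ell_t(\pi(m))+m$ starts from $0$ and has increments $0$ or $2$.

Suppose first that $e(4L)\le r\omega$, say $f_2(\pi(4L))\le-4L+r\omega$. Then $0\le f_1+f_2\le r\omega$ on $\pi([0,4L])$, and $f_1-f_2$ goes from $0$ to more than $4L$ along this path. The path thus contains a tie $z$ of $\ell_{t+2L}$ with label at most $r\omega$. By confluence,
\[\dgr(x,z)\ge f_1(z)=L+\dgr(\gamma(t+L),z),\]
so $t$ is good.

Suppose next that $e(4L)>r\omega$. For each even $b\in(0,r\omega]$, the height function $\ell=\min(f_1,f_2,f_3+b)$ has sources $v_1,v_2,v_3$, and $x$ is a lowest pinch of type $12$. Assume that $\ell$ is generic. We claim that $\mathcal E$ holds, up to exchanging $1$ and $2$. For $z,z',J$ as in (E2), the path from $v_1$ to $v_2$ through $z'$ and $z$ gives
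\[0\le\ell(z')+\dgr(z',z)+\ell(z)\le2\big(\ell(z)+\ell(z')-\min\nolimits_J\ell\big),\]
which is (E2).

For (E1), let $m<4L$ be the last index with $e(m)=b$, and put $z=\pi(m)$. Then $f_3(z)+b$ equals $\ell_t(z)$, say $f_2(z)$. There is a descent from $z$ to $v_2$, and another one to $v_3$ along $\pi$. They part at once by the choice of $m$, so $z$ is a pinch of type $23$. Along the first one $f_1+f_2\le b$, while $f_1-f_2$ goes from at most $8L$ to more than $10L$. This descent therefore meets a tie of $\ell_{t+5L}$ with label at most $r\omega$, and by confluence it passes through $\gamma(t+6L)$.

Thus both $x$ and $z$ lie above $\gamma(t+6L)$ in the cell $2$. In this cell, successors are the same as for the single source $v_2$, because at its vertices every edge going down for $f_2$ also goes down for $\ell$. The cell does not contain the edge between $\gamma(t-1)$ and $x$. Its subtree above $\gamma(t+6L)$ therefore only uses edges of $J_{t+6L}\setminus J_{t-1}$, and lightness gives (E1).

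Distinct pairs $(t,b)$ give distinct height functions. By Lemmas~\ref{lem:enc} and~\ref{lem:three}, the expected number of levels in this second case is at most $C\omega\,\mu_3(\mathcal E)/r+o(\omega)=O(r^c\omega)$.

\emph{Construction of a route.} We now code $M$ from the source $v_3$. Cut $\gamma$ into $\lesssim1/r$ segments of length $r\omega$. A segment on which $\dgr(v_3,\cdot)$ is monotone is a descent. It meets at most one pinch, so it is a route with boundedly many links, whose cost is its length.

Any other segment either contains no good level, or contains an end of a maximal monotone run of length at least $L$. With probability $1-O(r^c)$, there are thus at most $r^{c-1}$ such segments, for a smaller $c>0$. By Proposition~\ref{prop:vol}, each of them meets $\lesssim1$ of the $r$-blocks. Follow it and erase the repetitions in the sequence of blocks visited. This gives a route with $\lesssim1$ links and rescaled cost $\lesssim r$.

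Letting $n\to\infty$, we obtain $D^N(\xi,\xi')\le D^*(\xi,\xi')+r^{c/2}$ with probability $1-O(r^c)$, for $N=\lceil r^{-2}\rceil$. Finally, $D^{N+2}(s,t)\le D^N(s',t')+D^\circ(s,s')+D^\circ(t,t')$. Markov's inequality and Lemma~\ref{lem:mod} then extend the approximation from most pairs to all pairs.
\end{proof}

\section{From the sphere to the other surfaces}\label{sec:surfaces}

Fix $\S$ and an arbitrary $\theta$, and choose finite sequences $\theta^{(k)}$ which converge to $\theta$ coordinatewise. Let $\P_k$ be the normalised measure $\mu^\S$ associated with $\theta^{(k)}$, with the origin of the contour as a mark.

\begin{lem}\label{lem:diag}
Under $\P_k$ the codings are tight, and for every subsequential limit $(Z,D^*)$ has the law of Sec.~\ref{sec:limit}. If $h\ge1$, the total masses of $\mu^\S$ are bounded below, and the variables $\varrho$, $\Theta_C$, and $\Theta/(1+N_e)$ are tight, where $N_e$ is the number of beads of the chain $e$.
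\end{lem}

\begin{proof}
Fix $k$ and consider mobiles with degrees $\lfloor n\theta^{(k)}_i\rfloor$. They are gluings of discrete loops, so the counting argument of Lemma~\ref{lem:enc} shows that they converge to $\P_k$. A fast enough diagonal sequence satisfies~\eqref{eq:H} and has the same limits as $(\P_k)$. The first claim is then Proposition~\ref{prop:coding}. Its proof also shows that the total weight, $\varrho$, $\Theta_C$, and the durations $T_e$ have finite positive limits. We conclude by Lemma~\ref{lem:core}, in which $N_e$ is Poisson with mean $\Theta T_e$.
\end{proof}

\begin{prop}\label{prop:surface}
For every $\eta>0$ there exists $N$ such that $\P_k(\sup(D^N-D^*)>\eta)\le\eta$ for all $k$.
\end{prop}

\begin{proof}
For $h=0$ this is Proposition~\ref{prop:sphere}, so let $h\ge1$. By Lemma~\ref{lem:diag}, we may restrict to the event that the variables listed there are at most some $K$. The constants below depend on $K$. Let $\M$ be the space of the coding. It is a real tree with finitely many identifications.

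\emph{Comparison with a looptree.} Undo $h$ pinches, chosen uniformly amongst the sets whose removal leaves a looptree $\mathcal L$. There are at least $(\Theta/K)^h$ such sets, whereas the ways of adding $h$ pinches to $\mathcal L$ have mass at most $\Theta^{2h}$. In view of the normalisation of $\nu$, its image is at most a constant times the law of the looptree under $\mu_1$.

Our labels are those of $\mathcal L$ conditioned on $Y=0$, where $Y\in\mathbb R^h$ lists the label differences across the undone pinches. The covariance matrix of $Y$ has entries at most $K$ and determinant at least $cK^{-2}$. Its eigenvalues are therefore at least some $\kappa>0$.

We cut $\mathcal L$ at boundedly many points of the core so that each component, or \emph{part}, contains a length at most $\kappa/(2h)$ of the core. To do so, cut the nodes into short arcs, and sweep each chain, cutting both arcs of the current bead at regular intervals of length.

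Fix a part $P$. Conditioning on the label increments on $P$ amounts to contracting $P$. Resistances are $1$-Lipschitz in the edge lengths, so this lowers the variance of each $Y_i$ by at most $\kappa/(2h)$. The conditional density of $Y$ is thus bounded by a constant. Keep the increments on $P$, and resample the others as in an unconditioned looptree. We obtain a spherical coding, with space $\M^P$, whose law is at most a constant times $\mu_1$.

By Propositions~\ref{prop:vol} and~\ref{prop:sphere}, we can choose $r$ small and then $N$ large so that, with probability close to $1$, every $\M^P$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each path of length at most $r$ meets at most $r^{-1/4}$ of the $r$-blocks, and these have oscillation at most $r^{3/4}$.
\item $D^N\le D^*+r^2$ everywhere.
\end{enumerate}

\emph{Rays.} The cut points and the undone pinches divide $\T$ into boundedly many intervals. Each interval lies in one part, and the contour of $\mathcal L$ consists of the same intervals, reordered and possibly reversed. A \emph{ray} is the branch of the tree coded by $Z$ which goes from an end of one of these intervals to the minimum. It is a geodesic of $\M$, and each piece of it is a single link.

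A time $s$ in an interval $[t,t']$ lies off the rays of the tree if and only if $Z_s>\max(\min_{[t,s]}Z,\min_{[s,t']}Z)$. Each component of the complement of the rays in the tree is coded within one interval, and the pinches of $\mathcal L$ do not join different parts. The complement of the rays in $\M$ is therefore a disjoint union of open sets $O_P$. The set $O_P$, with its paths and routes, only depends on $\mathcal L$ and on the increments on $P$. It appears identically in $\M^P$.

\emph{Close points.} Take two points of $\M$ at distance at most $r$. Rerouting a geodesic along the rays, we join them by boundedly many pieces of rays and of paths whose interiors lie in some $O_P$, with total length at most $r$. By (a), each of the latter paths is covered by the images of $O(r^{-1/4})$ intervals of oscillation at most $r^{3/4}$. The two points are therefore joined by a route with $O(r^{-1/4})$ links and cost $O(r^{1/2})$.

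\emph{General points.} Place points $x_0,x_1,\dots$ at spacing $r/3$ along a geodesic of $\M$. If $x_i$ is at distance more than $r$ from the rays, then its ball of radius $r$ is also a ball of some $\M^P$. By (b), there is a route from $x_i$ to $x_{i+1}$ with $N$ links whose cost exceeds their distance by at most $r^2$.

Otherwise $x_i$ is within distance $r$ of a ray. Let $x_l$ be the last point within distance $r$ of this ray. We go from $x_i$ to the ray, along the ray, then to $x_l$, and then to $x_{l+1}$. By the previous paragraph, the excess cost is $O(r^{1/2})$. This happens at most once for each ray.

The total excess is $O(r^{1/2}+r\operatorname{diam}\M)$, and the number of links is bounded in terms of $r$, $N$, and $\operatorname{diam}\M$. The diameter is tight, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Since $D^*\le D^\circ$, the triple $(Z,\Lambda,D^*)$ under $\P_k$ converges along a subsequence to some $(Z,\Lambda,D)$. Each $D^N$ is a continuous function of the coding, so in the limit $D\le D^N$ for all $N$. By Proposition~\ref{prop:surface}, we also have $\inf_ND^N\le D$. Hence $D=D^*$, and~\eqref{eq:finite} passes to the limit. Lemma~\ref{lem:diag} identifies the law of $(Z,D^*)$.
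\end{proof}

\appendix
\section{On the convergence of mobiles}\label{sec:app}

We prove Proposition~\ref{prop:coding}. We drop the index $n$ from $d_{n,i}$ and $\sigma_n$.

\subsection{The sphere}

Let $X^n$ be the \L ukasiewicz path of the looptree, divided by $\sigma$, and shift time by a uniform amount. Marzouk~\cite[Theorem~B and Sec.~7]{Mar24} proved that under~\eqref{eq:H} the pair $(X^n,Z^n)$ converges in distribution to the pair $(X,Z)$ of Sec.~\ref{sec:limit}, for the Skorokhod and uniform topologies. Given the looptree, $Z^n$ is asymptotically Gaussian, and a mixture of centred Gaussian laws is Gaussian only if it is trivial. The labels thus converge conditionally on the looptree, which allows us to keep track of any given large loop.

The white vertices correspond to the negative steps of $X^n$. These form a uniform subset of the steps, whose size tends to infinity, which gives the last claim of the proposition.

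Two corners $s<t$ belong to the same vertex when $X^n_s=X^n_t=\min_{[s,t]}X^n$. Every limit of such pairs lies in $\Lambda$. For the converse, note that almost surely the values $X_{t-}$ at jump times and at local minima are all distinct. This is clear for finite $\theta$. Otherwise, given the increments on two separated rational intervals, the increment between them has no atom, since it contains a Gaussian term or infinitely many independent Bernoulli terms.

Now take a pair $(s,t)$ as in the definition of $\Lambda$, and let $y=X_{t-}$. Splitting it once if necessary, we may assume that $X_{u-}>y$ on $(s,t)$. If $X_{s-}=y<X_s$, then $X$ goes below $y$ just after $t$, so the discrete loop opened near $s$ is closed near $t$. If $X_s=y$, take the last time before the midpoint at which $X^n\le y+\varepsilon$, and the next return to the same value. This pair tends to $(s,t)$ as $n\to\infty$ and then $\varepsilon\to0$. Every limit of $\Lambda^n$ thus defines the same $D^*$ as $\Lambda$.

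\subsection{The other surfaces}

\emph{Weights of cores.} Number the black vertices, and insert an extra black leaf in the root corner. Removing the other leaves repeatedly gives a subdivision of a rooted kernel, whose nodes are black or white. Let $C$ be the set of numbered black vertices which survive. The core consists of their entire loops and has $L_n=1+\sum_{i\in C}d_i$ corners.

Put $E=\sum_id_i$ and $W=\sum_i(d_i-1)$, so that $\sigma/\sqrt2\le W\le\sigma^2/2$. By the cycle lemma, the other black vertices can be attached in $L_nE!/(W+1+|C|)!$ ways. A bead $i$ can be split in $d_i-1$ ways, and a black node of degree $q$ in $\binom{d_i-1}{q-1}$ ways. There are $h$ more chains than nodes, and $\sum(q-2)=2h-1$. As in Lemma~\ref{lem:core}, the law of the core is therefore proportional to the following measure.
\begin{itemize}[noitemsep]
\item A node is the black vertex $i$ with weight $\binom{d_i-1}{q-1}\sigma^{1-q}$, or is white with weight $W\sigma^{1-q}$.
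\item The durations of the chains are sampled from the Lebesgue measure, and the bead $i$ arrives at rate $t_i=(d_i-1)/\sigma$.
\item The whole is weighted by $\varrho_n\,(L_n/\sigma)\,\pi_n\,\dist$. Here $\pi_n=\prod_{i\le|C|}(1+(1+i)/W)^{-1}$, and $\varrho_n$ is $(2\sigma)^{h/2}$ times the probability that independent uniform label bridges have zero holonomies.
\end{itemize}
Empty chains between two white nodes are excluded, but their weight $(W/\sigma^2)e^{-TW/\sigma}$ tends to $0$.

\emph{Convergence of shapes.} Since $\sum_i\binom{d_i-1}2+W=\sigma^2/2$, the node weights converge to those of Sec.~\ref{sec:limit}. Fix the durations, with sum $T$. Then $|C|/\sqrt W-T\sqrt W/\sigma\to0$ in probability, so $\pi_n-e^{-T^2W/(2\sigma^2)}\to0$. The beads are distinct with probability $\prod_i(1+Tt_i)e^{-Tt_i}$. As $\sum_it_i^2+W/\sigma^2=1$, these two terms yield the last two factors of~\eqref{eq:weight}.

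Given that they are distinct, the beads are present independently, at uniform times. Each fixed bead converges. A bead with arcs $m$ and $d-m$ has a centred label increment of variance $2m(d-m)/(d+1)$, whose average over $m$ is $d/3$. By a second moment bound, the small beads therefore contribute, per unit of time and after rescaling, a length $\theta_0^2/2$ to each side and a variance $\theta_0^2/6$.

\emph{Convergence of labels.} Fix a convergent sequence of shapes. The label bridges are those of a walk with centred geometric steps. Their increments over $m$ steps have fourth moment $O(m^2)$. The unconditioned labels thus converge along each loop and each side of a chain, by the invariance principle for bridges, Lindeberg's theorem, and Kolmogorov's criterion.

Say that the convergence of a piece is \emph{local} if it still holds with prescribed label differences between its attachment points, together with the bounded convergence of the rescaled point probabilities. This is classical for a macroscopic loop, and follows by convolution for a chain which contains one.

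It also holds for every chain when $\theta_0>0$. Indeed, the increments of beads have log-concave laws, and so do their sums. For such laws, the central limit theorem implies the uniform local one~\cite{Ben73}. Applying this to the last portion of the chain gives the local convergence of the rest, and applying it to the first portion gives tightness near the end.

Fix a spanning tree of the kernel. Each of the $h$ other edges either converges locally or ends at a macroscopic node. It thus provides a locally convergent coordinate which appears, with coefficient $\pm1$, in its own holonomy and in no other one. Hence $\varrho_n\to\varrho$, and the conditioned labels converge.

\emph{Uniform integrability.} Let $\delta_a=d_a/\sigma$ for a black node and $\delta_a=1/\sigma$ for a white one. The bound~\eqref{eq:heat} also holds for geometric steps. At a black node of degree $q$, measure the labels of the attachment points relative to the one leading to the root. By~\eqref{eq:heat}, their joint law is at most $C\prod u^{-1/2}$ times that of $q-1$ independent two-sided geometric variables of scale $\sqrt{d_a}$, where $u$ runs over the relative lengths of the arcs. By log-concavity, the point probabilities of a chain of variance $2\sigma R_e$ are at most $C(1+\sigma R_e)^{-1/2}$.

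Orient the $h$ edges outside the spanning tree in a balanced way, so that a node of degree $q$ is the head $a(e)$ of at most $\lceil(q-1)/2\rceil\le q-2$ of them. Then
\[\varrho_n\le C\prod_{\text{arcs of black nodes}}u^{-1/2}\ \prod_e(R_e+\delta_{a(e)})^{-1/2}.\]
Raise this to the power $3/2$. The first product is integrable, and as in Lemma~\ref{lem:chain}(ii) we may replace $R_e$ by the rescaled length $S_e$.

The weight of a node $a$ is at most $\delta_a^{q-3}w_a$, where $w_a$ is its weight in degree $3$. The factor $\delta_a^{q-3}$ absorbs all but one of the terms attached to $a$. For the last one we use $\sum_aw_a\E[(S_e+\delta_a)^{-1}]\le2/T_e$. This follows from Mecke's formula for black nodes, and from $\E[1/(1+N_e)]\le\sigma/(WT_e)$ for white ones.

Given the durations, the integral of $\varrho_n^{3/2}$ is therefore at most $C\prod_e(1+T_e^{-3/4})$. Since $\sum_it_i^2\ge1/2$, Lemma~\ref{lem:chain}(iv) holds here with other constants. By H\"older's inequality the weights are uniformly integrable, and large durations contribute little. So the total weight converges to a finite limit, and the labelled cores converge in distribution.

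\emph{Forests.} Given the labelled core, the remainder is distributed as the looptrees attached to an extra loop of length $L_n$ in a uniform planar mobile with the unused degrees. The spherical case applies to this mobile. The projection of $\T$ onto the extra loop is read from a running infimum of $X^n$, so it converges uniformly. Replacing the labels of this loop by those of the core gives the convergence of $Z^n$.

A pair of $\Lambda^n$ either belongs to the planar relation or lies over two corners of one vertex of the core. These pairs of corners converge to the pairs added in Sec.~\ref{sec:limit}, and all the times spent at one point of the extra loop are already identified. This identifies $D^*$. Finally, the two mobiles have the same white vertices up to $O(|C|+1)=o(W)$ identifications, which gives the last claim.\qed

\end{document}
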